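\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}\newcommand{\tp}{\mathrm{top}}
\DeclareMathOperator{\dis}{dis}\DeclareMathOperator{\Var}{Var}
\title{Costello's conjecture via lattice point counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a polynomial of degree $d\ge2$ in $n$ independent Rademacher variables, and suppose that at least $bn^{d-1}$ coefficients must be changed to make $F$ reducible. The repaired form of a conjecture of Costello predicts that $\PP[F=0]\le b^{-1+o(1)}$. Grebennikov and Kwan proved this for $d\ne3$ when $F$ has bounded Chow rank. We remove the rank assumption, and so prove the conjecture for every $d\ne3$, over both $\RR$ and $\CC$. For $d=3$ we obtain the exponent $0.922$, and the only missing input is the affine dimension growth conjecture for cubics.

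These results follow from an inverse theorem: if $\PP[F=0]\ge b^{-1+\eps}$, then $F$ is close to a polynomial with a factor of bounded Chow rank, and this factor comes from a hypersurface with correspondingly many integer points.
\end{abstract}

\section{Introduction}

We write $\xi=(\xi_1,\dots,\xi_n)$ for a vector of independent Rademacher random variables, so $\xi$ is uniform on the cube $\{-1,1\}^n$.

By the theorem of Littlewood--Offord and Erd\H os \cite{LO,Erd}, a linear form with $n$ nonzero coefficients vanishes at $\xi$ with probability $O(n^{-1/2})$. The analogous problem in higher degree was studied in \cite{CTV,Cos,MNV,KS}, and was recently settled by the argument presented in \cite{Gre}: a multilinear polynomial $F$ of degree $d$ with $bn^{d-1}$ nonzero coefficients of degree $d$ satisfies
\[
\PP[F(\xi)=0]=O_d(b^{-1/2}).
\]
Multiples of $t_1+\dots+t_n$ show that this is sharp. This paper is about what happens when $F$ has no such factor.

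\subsection{Robustly irreducible polynomials}

A polynomial $F$ of degree $d$ in $n$ variables is \emph{$b$-far} from a family of polynomials if $F-G$ has at least $bn^{d-1}$ nonzero coefficients for every $G$ in the family. The zero polynomial counts as reducible, and as a form of every degree.

Costello \cite{Cos} conjectured that the vanishing probability drops to about $n^{-d/2}$ when $F$ is $\Omega(n)$-far from reducible. Kwan, Sah and Sawhney \cite[Appendix B]{JKSW} disproved this for $d\ge3$. If $L_1,\dots,L_{2d}$ are sums over disjoint blocks of variables, then $L_1\cdots L_d-L_{d+1}\cdots L_{2d}$ is robustly irreducible and vanishes with probability $\Omega(1/n)$. The repaired conjecture, due to Jin, Kwan, Sauermann and Wang \cite{JKSW} for $b=\Omega(n)$ and to Grebennikov and Kwan \cite{GK} for general $b$, asserts the bound $b^{-1+\eps}$.

For $b=\Omega(n)$, this bound was proved in \cite{JKSW} for $d$-multilinear forms, together with the bound $n^{-13/24+\eps}$ for complex quadratics. Grebennikov and Kwan \cite[Theorem 1.1(2)]{GK} proved it over $\CC$ when $d\ne3$ and $F$ has bounded \emph{Chow rank}, that is, when $F$ is a polynomial in boundedly many linear forms. For general $F$, even a power saving over $n^{-1/2}$ is posed as a conjecture in \cite[Conjecture 1.7]{JKSW} and recorded as open in \cite{Gre}. Put
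\[
\kappa=\tfrac32-\tfrac1{\sqrt3}=0.9226\ldots
\]

\begin{theorem}\label{main}
Let $\FF\in\{\RR,\CC\}$, $d\ge2$, $b\ge1$ and $\eps>0$. Let $F\in\FF[t_1,\dots,t_n]$ have degree $d$ and be $b$-far from the polynomials of degree at most $d$ that are reducible over $\FF$. Then
\[
\PP[F(\xi)=0]=\begin{cases}O_{d,\eps}(b^{-1+\eps})&\text{if }d\ne3,\\ O_\eps(b^{-\kappa+\eps})&\text{if }d=3.\end{cases}
\]
\end{theorem}

The exponent $1$ is optimal by the example above. We fall short of it for $d=3$, for the same reason as \cite{GK}: the required count of integer points on affine cubics is not known.

Over $\CC$ we can weaken the hypothesis. The next theorem shows that a linear factor is the only obstruction to a power saving, which answers the complex case of \cite[Question Q1]{JKSW}.

\begin{theorem}\label{linear}
Let $d\ge2$, $b\ge1$ and $\eps>0$. Let $F\in\CC[t_1,\dots,t_n]$ have degree $d$ and be $b$-far from the degree-$d$ forms divisible by a linear form. Then $\PP[F(\xi)=0]=O_{d,\eps}(b^{-\kappa+\eps})$. If $F$ is also $b$-far from the degree-$d$ forms divisible by a cubic form, then $\PP[F(\xi)=0]=O_{d,\eps}(b^{-1+\eps})$.
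\end{theorem}

\subsection{An inverse theorem}

Both results are consequences of the following reduction to lattice point counting, which holds in every degree. We write $g^{\tp}$ for the leading form of a polynomial $g$.

\begin{theorem}\label{inverse}
Fix $d\ge2$, $0<\eps<1/2$ and a field $\FF\subseteq\CC$. There is $r_0$ such that the following holds for $b\ge r_0$. Let $F\in\FF[t_1,\dots,t_n]$ have degree $d$ and at least $bn^{d-1}$ nonzero coefficients, and suppose that $\rho:=\PP[F(\xi)=0]\ge b^{-1+\eps}$. Then there are $r\le r_0$, an irreducible $g\in\FF[u_1,\dots,u_r]$ of degree at most $d$, linear forms $L_1,\dots,L_r$ and a form $G$ of degree $d-\deg g$, all over $\FF$, such that:
\begin{enumerate}
\item[(1)] $F-g^{\tp}(L_1,\dots,L_r)\,G$ has fewer than $bn^{d-1}$ nonzero coefficients;
\item[(2)] for some $B\in[b^{1/2-\eps},b^{1/2}]$, the polynomial $g$ vanishes on at least a $b^{-\eps}\rho$ fraction of $\ZZ^r\cap[-B,B]^r$.
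\end{enumerate}
\end{theorem}

\subsection{Organization of the paper}

Section~\ref{outline} outlines the proof, and Section~\ref{prelim} collects notation and quoted results. Sections~\ref{transfer}--\ref{cluster} develop three independent tools. Section~\ref{densecase} combines them to treat the case $b=n^{1-o(1)}$, and Section~\ref{proofs} deduces the theorems above.

\section{Proof outline}\label{outline}

There are two obstacles to removing the rank assumption in \cite{GK}. First, $F$ may be built from nonlinear polynomials of high rank, as in $L_1Q_1+L_2Q_2$. Second, even if $F$ is close to a polynomial $f(L_1,\dots,L_r)$, the sparse error may have high rank, and it cannot be removed by fixing a modest number of variables.

\textbf{Local structure.} We restrict $F$ to a random subcube of dimension $n^\gamma$ through a zero $x$. There we write $F=f(Q_1,\dots,Q_m)$, with $m$ bounded and the $Q_i$ generic in a suitable sense. A sparse quadratic error, for example, becomes linear on this subcube, with coefficients that depend on $x$. The $Q_i$ also depend on $x$, but they all come from one space of global polynomials of bounded dimension.

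\textbf{Transference.} Our main tool, Theorem~\ref{T}, says that polynomials which are linear on small random subcubes behave like integer variables of size $n^{1/2-\gamma}$. To prove it, we average over a random parallelepiped of polylogarithmic dimension. This average changes by a relative amount of only about $n^{-1/2}$ when a few coordinates are resampled. On the other hand, the parallelepiped carries so little information that one such resampling can imitate a fixed lattice step at all its vertices simultaneously. So we can take almost $\sqrt n$ lattice steps.

\textbf{Two kinds of zeros.} If the vanishing of $f$ at $x$ is forced by the locally linear $Q_i$ alone, transference leads directly to a lattice point count. The other zeros are rare. If they had measure $n^{-1+\eps}$, they would cluster in small subcubes with density above $n^{-1/2+\eps/2}$, so these subcubes would contain many combinatorial boxes of zeros. Taking differences along a box produces roughly one locally linear constraint per vertex. By transference each constraint costs about $n^{-1/2}$, which is a contradiction. The use of many copies of a block of variables here follows the decoupling arguments of \cite{Cos,JKSW}.

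\section{Notation and preliminaries}\label{prelim}

We work with a sequence of instances in which $n\to\infty$, and we pass to subsequences freely. ``Bounded'' means bounded along the sequence. A quantity is \emph{small} if it is at most $n^{-c}$ for a constant $c>0$, \emph{tiny} if it is at most $n^{-\omega(1)}$, and \emph{substantial} if it is at least $n^{-o(1)}$. If the quantity depends on a point, these bounds are uniform in the point. We often use the following diagonal argument. Suppose that, for each fixed $c>0$, a quantity exceeds $n^{-c}$ at all but an $o(1)$ proportion of the points. Then it is substantial at all but an $o(1)$ proportion of the points. The same holds for countably many quantities simultaneously.

\textbf{Cells.} Let $\mu$ be the uniform measure on $\{-1,1\}^n$. Polynomials on the cube are taken to be multilinear, with coefficients in $\FF$ unless stated otherwise, and $\partial_S=\prod_{i\in S}\partial/\partial x_i$. A \emph{bounded space} is a vector space of polynomials of bounded dimension and bounded degree. The \emph{cell} $(\Sigma,x)$ is the set of points agreeing with $x$ outside $\Sigma\subseteq[n]$. The degree of $G$ on this cell is
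\[
\max\{|S|:S\subseteq\Sigma,\ \partial_SG(x)\ne0\}\in\{-\infty,0,1,\dots\}.
\]
The \emph{profile} of a space $\cA$ on a cell is the function assigning to each $G\in\cA$ its degree on that cell.

\textbf{Kernels.} A \emph{$t$-kernel} is a function on $t$-tuples of distinct indices. Its \emph{density} is the fraction of tuples on which it is nonzero. We identify a multilinear form of degree $t$ with the symmetric $t$-kernel of its coefficients, and we multiply such forms modulo $x_1^2,\dots,x_n^2$. The \emph{$t$-th kernel of $G$ at $x$} is $S\mapsto\partial_SG(x)$, for $|S|=t$.

\textbf{Lattice points.} Following \cite{GK}, for $S\subseteq\CC^r$ let $d_S(B)$ be the supremum, over invertible affine maps $\varphi:\FF^r\to\FF^r$, of the fraction of $u\in\ZZ^r\cap[-B,B]^r$ with $\varphi(u)\in S$. If $r$ is bounded and $S$ is a variety of bounded degree and codimension at least $c$, then the Schwartz--Zippel lemma \cite[Proposition 6.6]{GK} gives
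\begin{equation}\label{SZ}
d_S(B)=O(B^{-c}).
\end{equation}

We quote three further results.

\begin{theorem}[{\cite[Theorem 1.3]{GK}}]\label{GKthm}
Let $S\subseteq\CC^r$ be a variety of degree at most $D$ and codimension at least $c$. If $a_1,\dots,a_n\in\CC^r$ contain $w$ disjoint bases, then $\PP[\sum\xi_ia_i\in S]=O_{r,D}(w^{-c/2})$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 1.2 and 1.6]{Gre}}]\label{Grethm}
(1) Let $F$ be a complex multilinear polynomial of degree $e\ge1$. If $w$ disjoint monomials of degree $e$ have coefficients of modulus at least $\sigma>0$, then $\PP[|F(\xi)|\le\sigma]=O_e(w^{-1/2})$.

(2) If $f:\{-1,1\}^n\to[0,1]$ is a ratio of real polynomials of degree at most $e$, then $\sum_i\EE(f(\xi)-f(\xi^{(i)}))^2=O(e\sqrt n)$. Here $\xi^{(i)}$ is $\xi$ with its $i$-th coordinate flipped.
\end{theorem}

The earlier bounds of \cite{Kane,MNV}, which lose logarithmic factors, would serve equally well.

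\begin{theorem}[Affine dimension growth]\label{DG}
Let $\FF\in\{\RR,\CC\}$, and let $g\in\FF[u_1,\dots,u_r]$ be irreducible of degree $k$ and not a polynomial in two linear forms. The fraction of $\ZZ^r\cap[-B,B]^r$ on which $g$ vanishes is $O_{k,r,\eps}(B^{-2+\eps})$ if $k\ne3$, and $O_{r,\eps}(B^{-2\kappa+\eps})$ if $k=3$.
\end{theorem}

For absolutely irreducible multiples of rational polynomials this is due to Vermeulen \cite[Theorem 1.2]{Ver} when $k\ge3$, building on Salberger \cite{Sal}, and to Browning and Gorodnik \cite[Theorem 1.11]{BG} when $k=2$. In all other cases, \cite[Proposition 6.9]{GK} applied to the complex factors of $g$ places the integer zeros on a variety of codimension two and bounded degree, and \eqref{SZ} applies.

\section{Reduction to lattice point counting}\label{transfer}

Fix $0<\gamma<1/10$ and $r\ge1$. Put $p=n^{\gamma-1}$, $N=\lceil n^\gamma\rceil$ and $K=\lceil\log^6n\rceil$. Choose a uniformly random tuple $V=(v_1,\dots,v_r)$ of distinct indices. Independently place each other index in one of $N$ \emph{batches}, each with probability $p$, and otherwise in a uniformly random one of $K$ \emph{blocks}. Let $\Sigma_t$ consist of $V$ and the first $t$ batches. Choose $t\in[N-1]$ uniformly, let $\Sigma=\Sigma_t$, and let $J$ be batch $t+1$.

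We call $(V,\Sigma)$ a \emph{$\gamma$-sample}. The set $\Sigma$ is uniformly random given its size, and $n^\gamma/2\le|\Sigma|\le2n^{2\gamma}$ except with tiny probability.

\begin{theorem}[Transference]\label{T}
Let $\cA$ be a bounded space. To each profile $\tau$ of $\cA$ attach a tuple $\lambda^\tau\in\cA^r$ with $\tau(\lambda^\tau_i)\le1$ for all $i$, and a variety $S^\tau\subseteq\CC^r$ cut out by polynomials of bounded degree. Let $Y\subseteq\{-1,1\}^n$. Suppose that for each $y\in Y$, with substantial probability over a $\gamma$-sample, the profile $\tau$ on $(\Sigma,y)$ satisfies
\[
\lambda^\tau(y)\in S^\tau\qquad\text{and}\qquad M:=\big(\partial_{v_j}\lambda_i^\tau(y)\big)_{i,j}\text{ is invertible}.
\]
Then, with $B=n^{1/2-\gamma}$,
\[
\mu(Y)\le n^{o(1)}\sup_\tau d_{S^\tau}(B)+n^{-\omega(1)}.
\]
\end{theorem}

We need two lemmas. The first discards linear forms without additive structure, and is a variant of the decoupling argument in \cite[Section 7]{GK}.

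For a complex affine function $\sum a_ix_i+a_0$ on a cell, let $\dis$ denote the largest size of a set $I$ such that the $2^{|I|}$ sums $\sum_{i\in I}\pm a_i$ are distinct. Every $a_i$ is a $\{0,\pm1\}$-combination of the coefficients in such a largest set. So all signed sums of coefficients lie in a set of size at most $(2n+1)^{\dis}$. Put $m=\log^{2r+2}n$.

\begin{lemma}\label{disorder}
Let $\lambda$ be an affine map from a cell to $\CC^r$. There is a subspace $W\subseteq\CC^r$, depending only on the linear part of $\lambda$ and spanned by vectors $c$ with $\dis(c\cdot\lambda)\le m$, with the following property. If $S$ is cut out by polynomials of bounded degree, then only a tiny fraction of the points $x$ of the cell satisfy $\lambda(x)\in S$ and $\lambda(x)+W^\perp\not\subseteq S$.
\end{lemma}

\begin{proof}
Let $m_j=\log^{2j+2}n$, and let $W_j$ be the span of the $c$ with $\dis(c\cdot\lambda)\le m_j$. Take the first $j\le r$ with $W_j=W_{j+1}$, and let $W=W_j$. Choose linear coordinates $(z',z'')$ on $\CC^r$ such that $z'$ is given by a basis of $W$. Then $z'(\lambda)$ takes $\exp(O(m_j\log n))$ values. If the fibre over such a value is not contained in $S$, then $S$ meets it inside the zero set of a nonzero polynomial in $z''$ of bounded degree. Every nonzero combination of the coordinates of $z''(\lambda)$ has $\dis>m_j\log^2n$. By a union bound, it suffices to prove the following claim.

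\emph{If every nonzero combination of the coordinates of an affine map $z$ has $\dis\ge Dk$, then every nonzero polynomial $P$ of degree at most $D$ satisfies $\PP[P(z)=0]\le2\cdot2^{-k/2^D}$.}

We induct on $D$, and may assume $\deg P=D\ge1$. The directions along which $P^{\tp}$ has zero derivative form a proper subspace. Choose a nonzero linear form $c$ vanishing on it, and $k$ variables on which $c(z)$ has distinct signed sums. Write $z=X+X_0$, where $X$ is the contribution of these variables, and let $X'$ be an independent copy of $X$. By Cauchy--Schwarz,
\[
\PP[P(z)=0]^2\le\PP[P(X+X_0)=P(X'+X_0)].
\]
We have $c(X)\ne c(X')$ except with probability $2^{-k}$. In that case the difference of the two sides has degree exactly $D-1$ in $X_0$. Removing $k$ variables lowers each $\dis$ by at most $k$, so induction bounds the right side by $2^{-k}+2\cdot2^{-k/2^{D-1}}$. This proves the claim.
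\end{proof}

For $\epsilon\in\{-1,1\}^K$, let $x^\epsilon$ be obtained from $x$ by multiplying the coordinates in block $a$ by $\epsilon_a$, for each $a$. Averaging over such a parallelepiped is in the spirit of Bogdanov and Viola \cite{BV}. Write $\EE_J$ for the average over $x_J$.

\begin{lemma}\label{smooth}
Condition on $\omega=(V,t,\Sigma,x_\Sigma)$, where $x$ is uniform. Let $\psi$ be a $\{0,1\}$-valued function of $x_{[n]\setminus\Sigma}$ determined by $\omega$, with mean $\rho$, and put $\Psi(x)=\EE_\epsilon\psi(x^\epsilon)$. Then
\[
\|\Psi-\rho\|_2\le o(\rho)+n^{-\omega(1)},\qquad\|\Psi-\EE_J\Psi\|_2\le\rho\sqrt p\log n+n^{-\omega(1)},
\]
where the norms are taken over $x$ and the placement of the indices outside $\Sigma$.
\end{lemma}

\begin{proof}
The indices outside $\Sigma$ are placed independently. Each lies in $J$ with some probability $p_1\le2p$, and in some batch with probability $p_2=O(n^{2\gamma-1})$. We have $\widehat\Psi(S)=\widehat\psi(S)\chi_S$, where $\chi_S\in\{0,1\}$ indicates that $S$ meets every block in an even number of elements. With $\theta=p_2+(1-p_2)K^{-1}\sum_a\epsilon_a$,
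\[
\EE\chi_S=\EE_\epsilon\theta^{|S|},\qquad\EE[\chi_S1_{S\cap J\ne\emptyset}]=\EE_\epsilon\big[\theta^{|S|}-(\theta-p_1)^{|S|}\big].
\]
Except with tiny probability, both $|\theta|$ and $|\theta-p_1|$ are at most $\theta_0=2\log^{-2}n$. Let $\delta=\log^{-3/2}n$. Hypercontractivity \cite[Chapter 9]{OD} gives
\[
\sum_S\delta^{|S|}\widehat\psi(S)^2\le\rho^{2/(1+\delta)}\le O(\rho^2)+n^{-\omega(1)}.
\]
For $S\ne\emptyset$ we have $\theta_0^{|S|}\le(\theta_0/\delta)\delta^{|S|}$ and $p_1|S|\theta_0^{|S|-1}\le(p_1/\delta)\delta^{|S|}$. Both bounds now follow from Parseval's identity.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T}}]
Put $\Delta=\sup_\tau d_{S^\tau}(B)$. For a point $y$, let $\tau$ and $M$ be as in the statement, and let $W$ be given by Lemma~\ref{disorder} for $\lambda^\tau$ on $(\Sigma,y)$. For $u\in\ZZ^r$, let $\psi_u(y)$ be the indicator of the event that
\[
M\text{ is invertible and }\lambda^\tau(y)+2Mu+W^\perp\subseteq S^\tau.
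\]
For each $y$, the average of $\psi_u(y)$ over $u\in[-B,B]^r$ is at most $\Delta$. By the hypothesis and Lemma~\ref{disorder},
\begin{equation}\label{start}
\EE[\psi_01_Y]\ge n^{-o(1)}\mu(Y)-n^{-\omega(1)}.
\end{equation}
We show that $\EE\psi_u$ varies slowly with $u$.

\emph{Step 1: good outcomes.} Let $\cG$ be the complex span of the polynomials $x\mapsto G(x^\epsilon)$, over all $G\in\cA$ and all $\epsilon$. As $G(x^\epsilon)$ has bounded degree in $\epsilon$, we have $\dim\cG\le\log^{O(1)}n$. Given $x$, let $\cF(\Sigma')$ be the span of those elements of $\cG$ that are affine on $(\Sigma',x)$ and have $\dis\le m$ there. Fix a basis of $\cF(\Sigma\cup J)$. For $i\in\Sigma\cup J$ let $a_i$ be the vector of coefficients of $x_i$ in the basis elements on the cell $(\Sigma\cup J,x)$. Put $X_I=\sum_{i\in I}\xi_ia_i$ and $\ell=\lceil\log^2n\rceil$. The outcome is \emph{good} if the following conditions hold.
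\begin{enumerate}
\item[(G1)] $\cG$ has the same profile on $(\Sigma,x)$ and on $(\Sigma\cup J,x)$.
\item[(G2)] $\cF(\Sigma)=\cF(\Sigma\cup J)$.
\item[(G3)] For each $v\in V$, the set $J$ contains $\ell$ disjoint sets $I$ such that $X_I$ and $X_I+2a_v$ are at total variation distance at most $1/2$.
\end{enumerate}
Condition (G1) says that each $G\in\cG$ which is nonzero on the larger cell has a monomial of top degree inside $\Sigma$ there. So goodness does not depend on $x_J$. It is also unchanged by $x\mapsto x^\epsilon$, since $\cG$ is invariant under this map.

For every fixed $x$, goodness fails with small probability. Indeed, the subspaces $\cF(\Sigma_t)$ and $\{G\in\cG:G\text{ has degree}\le e\text{ on }(\Sigma_t,x)\}$ decrease with $t$. So (G1) and (G2) fail for only $\log^{O(1)}n$ values of $t$.

For (G3), condition on $\Sigma\cup J$ and the blocks, which determines the $a_i$. For any $I'\subseteq\Sigma\cup J$, the entropy of $X_{I'}$ is at most $\log^{O(1)}n$. By independence, this also bounds the sum over $i\in I'$ of the mutual information between $\xi_i$ and $X_{I'}$. By Pinsker's inequality, $X_{I'\setminus i}-a_i$ and $X_{I'\setminus i}+a_i$ are therefore within distance $1/2$ for all but $\log^{O(1)}n$ indices $i\in I'$. Except with tiny probability, we can choose $\ell$ random disjoint subsets $I\subseteq J$ of size $\lfloor n^\gamma/\log^3n\rfloor$. By symmetry, $v$ is a uniformly random element of $I'=I\cup\{v\}$. A union bound gives (G3).

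\emph{Step 2: one lattice step.} Let $\Psi_u(x)=\EE_\epsilon\psi_u(x^\epsilon)$. Fix a good outcome, and let only $x_J$ and $u$ vary. At each vertex $x^\epsilon$, condition (G1) shows that $\tau$ and the linear part of $\lambda^\tau$ on $\Sigma$ do not depend on $x_J$. Hence neither do $M$ and $W$. So $\psi_u(x^\epsilon)$ depends only on the numbers $c\cdot(\lambda^\tau(x^\epsilon)+2Mu)$ for $c\in W$. By (G2), the polynomial $x\mapsto c\cdot\lambda^\tau(x^\epsilon)$ lies in $\cF(\Sigma\cup J)$. Consequently there is a function $\Xi$ with values in $[0,1]$ such that
\[
\Psi_u=\Xi\Big(\sum_{i\in J}x_ia_i+2\sum_ju_ja_{v_j}\Big).
\]

Let $a=\pm2a_v$ with $v\in V$, and let $\nu_1,\dots,\nu_\ell$ be the laws of the sums $X_I$ in (G3). The measure $\sigma_i=\min(\nu_i,\nu_i*\delta_{-a})$ has mass at least $1/2$ and satisfies $\sigma_i*\delta_a\le\nu_i$. Apart from a remainder of mass at most $2^{-\ell}$, the convolution $\nu_1*\dots*\nu_\ell$ equals
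\[
\sum_{i=1}^\ell(\nu_1-\sigma_1)*\dots*(\nu_{i-1}-\sigma_{i-1})*\sigma_i*\nu_{i+1}*\dots*\nu_\ell.
\]
So the law of $X_J+a$ is at most $\ell$ times the law of $X_J$, plus a measure of mass at most $2^{-\ell}$. For adjacent $u,u'\in\ZZ^r$ we conclude that
\begin{equation}\label{step}
|\EE_J\Psi_{u'}-\EE_J\Psi_u|\le\ell\,\EE_J|\Psi_u-\EE_J\Psi_u|+2^{-\ell}.
\end{equation}

\emph{Step 3: many steps.} Call $\omega$ \emph{typical} if $\PP[\text{good}\mid\omega]\ge1/2$. Fix a typical $\omega$, and put
\[
\rho_u=\EE[\psi_u\mid\omega],\qquad g(u)=\EE[1_{\rm good}\psi_u\mid\omega]=\EE[1_{\rm good}\EE_J\Psi_u\mid\omega].
\]
The last equality uses the two invariance properties of goodness. The first bound of Lemma~\ref{smooth} gives $g(u)\ge\rho_u/3-n^{-\omega(1)}$. The second bound and \eqref{step} then give
\[
|g(u')-g(u)|\le n^{-1/2+2\gamma/3}g(u)+n^{-\omega(1)}.
\]
Each $u\in[-B,B]^r$ is at most $rB$ steps from $0$, so $g(u)\ge g(0)/2-n^{-\omega(1)}$. Averaging over $u$ yields $\rho_0\le6\Delta+n^{-\omega(1)}$.

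If $\omega$ is not typical, Lemma~\ref{smooth} applied to $1_Y$ gives $\EE[1_{\rm not\ good}1_Y\mid\omega]\ge\frac13\EE[1_Y\mid\omega]-n^{-\omega(1)}$. Goodness fails with small probability for each $x$. So the atypical $\omega$ contribute at most $n^{-\Omega(1)}\mu(Y)+n^{-\omega(1)}$ to the left side of \eqref{start}. The typical ones contribute at most $6\Delta+n^{-\omega(1)}$, and the theorem follows.
\end{proof}

\section{Free families of forms}\label{freesec}

Let $T_1,\dots,T_m$ be symmetric $e$-kernels, with $e\ge1$. A \emph{test of order $l$} is a fixed nonzero formal integer combination of monomials
\[
\prod_{A\in\pi}T_{c(A)}(i_A),
\]
where $\pi$ is a partition of $[el]$ into sets of size $e$ and $c(A)\in[m]$. Evaluating a test gives an $el$-kernel in $(i_1,\dots,i_{el})$. A test of order $0$ is a nonzero integer. The family is \emph{free} if every test has substantial density.

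A test that nearly vanishes yields a decomposition, by the following observation. It is the device of differentiating a polynomial identity used in \cite{BDE,DK,BDLZ}.

\begin{lemma}\label{pin}
Let $\Phi$ be a test of order $l\ge1$ in which $T_{c_0}$ occurs. After reordering the arguments, there are $\Phi_1,\dots,\Phi_m$, each zero or a test of order $l-1$, with $\Phi_{c_0}\ne0$ and the following property. For each tuple $P=(i_{e+1},\dots,i_{el})$, the symmetrization of $\Phi(\,\cdot\,,P)$ agrees, on tuples avoiding $P$, with
\[
\sum_c\Phi_c(P)T_c-R_P.
\]
Here $R_P$ is a polynomial, of weighted degree $e$, in the forms $\partial_ST_c$ with $S\subseteq P$ and $0<|S|<e$.
\end{lemma}

\begin{proof}
Reorder so that some monomial contains $T_{c_0}(i_1,\dots,i_e)$. Let $\Phi_c$ be the coefficient of $T_c(i_1,\dots,i_e)$ in $\Phi$. In every other monomial, $[e]$ meets at least two parts of $\pi$. After fixing $P$ and symmetrizing, such a monomial becomes a multiple of a product of forms $\partial_ST_c$ as described.
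\end{proof}

Next we show that freeness survives random contraction, with a very small failure probability. Fix $k\ge1$ and $0<\beta<1/2$. Let $J$ be a uniformly random set of $s=\lceil n^\beta\rceil$ indices. Let $h_0\in\{-1,1\}^J$ be any vector determined by $J$, and let $h_1,\dots,h_k\in\{-1,1\}^J$ be independent and uniform. For $e\ge2$, define $(e-1)$-kernels on $[n]\setminus J$ by
\[
T_{c,a}=\sum_{j\in J}(h_a-h_0)_j\,T_c(j,\,\cdot\,)\qquad(c\in[m],\ a\in[k]).
\]

\begin{lemma}\label{contract}
For every constant $C$ and every test $\Phi$ in the $T_{c,a}$, there is a test $\Phi'$ in the $T_c$ with the following property. If $\Phi'$ has substantial density $\delta$, then $\Phi$ has density $\Omega(\delta)$ with probability $1-O(n^{-C})$.
\end{lemma}

\begin{proof}
Suppose that $\Phi$ has $t\ge1$ arguments, and let $R=\lceil4C/\beta\rceil$. Consider $R$ groups of $t$ disjointly supported vectors $u_1,\dots,u_{Rt}$, and extend kernels multilinearly. Let $\phi(j)\in\CC^{N}$ list the values $T_c(j,u_A)$, where $c\in[m]$ and $A$ ranges over the $(e-1)$-subsets of a single group. The determinant $\Theta=\det(\phi(j_1),\dots,\phi(j_N))$ is a nonzero formal polynomial. It is homogeneous of the same degree $q\ge1$ in each $u_i$.

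Let $u_i$ have indeterminate entries on a set $W_i$ of $q$ indices, and write $W=(W_1,\dots,W_{Rt})$. Let $\Phi'(W,j_1,\dots,j_N)$ be the coefficient in $\Theta$ of the product of all the indeterminates. Identifying the indices within each $W_i$ turns $\Phi'$ into $(q!)^{Rt}\Theta$. So $\Phi'$ is a test.

Suppose that $\Phi'$ has density $\delta$. Then at least a $\delta/2$ fraction of the $W$ are \emph{useful}, meaning that for generic values of the indeterminates, $\phi(j_1),\dots,\phi(j_N)$ is a basis for at least a $\delta/2$ fraction of the tuples $(j_1,\dots,j_N)$. Fix a useful $W$ and such values, and condition on $J$ avoiding $W$. Except with tiny probability, $(\phi(j))_{j\in J}$ contains $\sqrt s$ disjoint bases. Then the vector $(T_{c,a}(u_A))\in\CC^{kN}$ is a translate of a Rademacher sum whose coefficients contain $\sqrt s$ disjoint bases.

The $R$ equations saying that $\Phi$ vanishes on each group involve disjoint sets of coordinates, so they define a variety of codimension $R$. By Theorem~\ref{GKthm}, they all hold with probability $O(s^{-R/4})=O(n^{-C})$. If one of them fails, then by multilinearity $\Phi$ is nonzero on some tuple of indices from $W$.

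By Markov's inequality, with probability $1-O(n^{-C})$, at least half of the useful $W$ either meet $J$ or contain such a tuple. Only a small fraction of all $W$ meet $J$, so $\Phi$ has density $\Omega(\delta)$.
\end{proof}

\section{Clustering of zeros}\label{cluster}

The zeros of a polynomial are concentrated in about an $n^{-1/2}$ fraction of the small cells. We deduce this from an influence bound, in the manner of \cite{MNV,Gre}.

\begin{lemma}\label{clusterlem}
Let $F$ have degree $d\ge2$, and suppose that its degree-$d$ part has substantial density. Fix $0<\beta<1/4$, and let $J$ be a uniformly random set of a given size $s=O(n^\beta)$. There is a family $\mathcal C$ of cells such that:
\begin{enumerate}
\item[(1)] for every zero $x$ of $F$, we have $(J,x)\in\mathcal C$ with probability $1-o(1)$;
\item[(2)] for uniformly random $x$, we have $\PP[(J,x)\in\mathcal C]\le n^{-1/2+O_d(\beta)}$.
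\end{enumerate}
\end{lemma}

\begin{proof}
We first locate the scale of $F$ using a decision tree. Put $w=\lceil n^{1-2\beta}\rceil$, and perform stages $e=d,d-1,\dots,1$. At stage $e$, consider the restriction of $F$ to the current subcube. Let $\sigma_e\ge0$ be maximal such that $w$ disjoint monomials of degree $e$ have coefficients of modulus at least $\sigma_e$. Query the variables in a maximal disjoint family of degree-$e$ monomials whose coefficients have modulus greater than $\sigma_e$. These are fewer than $ew$ variables. By hypothesis $\sigma_d>0$.

Put $m_{d+1}=0$ and $m_e=\sigma_e+n^{d+1}m_{e+1}$. By induction, after stage $e$ all coefficients of degree at least $e$ have modulus at most $m_e$. Call stage $e$ \emph{dominant} if $\sigma_e\ge n^{d+1}m_{e+1}$; stage $d$ is dominant. At the start of a dominant stage, the terms of degree above $e$ contribute at most $\sigma_e/2$ to $|F|$. So Theorem~\ref{Grethm}(1) shows that $|F|\le\sigma_e/2$ has conditional probability $O(w^{-1/2})$.

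For each leaf of the tree, let $\sigma=\sigma_e/2>0$, where $e$ is the last dominant stage. We have shown that $\PP[|F|\le\sigma]=O(w^{-1/2})$. Moreover, all nonconstant coefficients on the leaf have modulus at most $m_1\le n^{O(1)}\sigma$.

Let $\mathcal C$ consist of the cells that contain a zero and lie inside a leaf. Each leaf fixes $O(w)$ variables, so (1) holds.

For (2), let $\nu$ be the $L^2$ norm of $F$ on a cell of $\mathcal C$. Since the cell contains a zero, $\nu\le n^{O(1)}\sigma$. If $\nu\le\sigma/2$, then $|F|\le\sigma$ on most of the cell, so these cells have total probability $O(w^{-1/2})$. Otherwise $\tau\le\nu<2\tau$ for one of $O(\log n)$ values $\tau=2^i\sigma$.

On such a cell, $G=|F|^2/\tau^2$ has degree at most $2d$, has mean in $[1,4]$, and has a zero. The supremum norm of a bounded-degree polynomial in $s$ variables is at most $s^{O_d(1)}$ times its $L^2$ norm. Therefore $G\le s^{O_d(1)}$ and $\Var G\ge s^{-O_d(1)}$, and hence $1/(1+G)$ has variance at least $s^{-O_d(1)}$ on the cell. On the other hand, apply Theorem~\ref{Grethm}(2) to $1/(1+G)$ on the leaf. By the Poincar\'e inequality, its expected variance on a random cell of the leaf is $O(s/\sqrt n)$. Markov's inequality and a sum over $\tau$ give (2).
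\end{proof}

\section{The dense case}\label{densecase}

\begin{proposition}\label{dense}
Fix $d\ge2$ and $0<\eps<1$. Let $F$ have degree $d$, let its degree-$d$ part $T$ have substantial density, and suppose that $\rho:=\PP[F(\xi)=0]\ge n^{-1+\eps}$. Let $T_1,\dots,T_{m_0}$ be forms of fixed degrees $e_1,\dots,e_{m_0}\in[d]$, such that those of each degree form a free family. Let $f_0$ be homogeneous of degree $d$ when its $i$-th variable has weight $e_i$, and suppose that $T-f_0(T_1,\dots,T_{m_0})$ has small density.

Then, along a subsequence, there are a constant $0<\gamma<\eps/4$ and an irreducible polynomial $g$ over $\FF$ in boundedly many variables such that
\[
d_{\{g=0\}}(n^{1/2-\gamma})\ge n^{-o(1)}\rho,
\]
and such that $g^{\tp}$ is a divisor of $f_0$ involving only variables of weight one.
\end{proposition}

Note that $f_0\ne0$, since $T$ has substantial density.

\subsection{Local presentations}

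We say that $G$ has \emph{local degree at most $e$} at $x$ if its $t$-th kernel at $x$ has small density for every $t>e$. For $e=-\infty$ this includes the condition $G(x)=0$.

Local degrees add under multiplication. The leading kernels multiply, up to a kernel of small density. Indeed, $\partial_S(GG')(x)$ depends only on the restrictions of $G$ and $G'$ to $(S,x)$, and these have the expected degrees for all but a small fraction of the sets $S$ of any bounded size.

A \emph{shape} is a list $(e_1,\dots,e_m)$ with entries in $[d]$ extending $(e_1,\dots,e_{m_0})$. We order shapes by the number of entries equal to $d$, then by the number equal to $d-1$, and so on; there is no infinite decreasing chain. A \emph{presentation} of this shape at $x$ consists of polynomials $Q_1,\dots,Q_m$ and a polynomial $f$ in $m$ variables, of weights $e_1,\dots,e_m$, such that:
\begin{itemize}
\item $Q_i=T_i$ for $i\le m_0$, and each $Q_i$ has local degree at most $e_i$ at $x$;
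\item $f-f_0$ has weighted degree less than $d$;
\item $F-f(Q_1,\dots,Q_m)$ has local degree $-\infty$ at $x$.
\end{itemize}
The next lemma is a local version of the usual regularization of polynomial systems (see for example \cite{GT}).

\begin{lemma}\label{present}
Along a subsequence, there are a bounded space $\cA\ni1$, a shape, a constant $c_0>0$ and a set $Y$ of zeros of $F$ with $\mu(Y)\ge n^{-o(1)}\rho$, such that each $x\in Y$ has a profile $\tau_x$ and a presentation $(Q,f)$ of this shape with $Q\in\cA^m$, satisfying the following.
\begin{enumerate}
\item[(1)] The presentation depends only on $\tau_x$, and $\tau_x(Q_i)\le e_i$ for all $i$.
\item[(2)] For any constant $c>0$, if $\Sigma$ is a uniformly random set of a given size in $[n^c,n^{c_0}]$, then $(\Sigma,x)$ has profile $\tau_x$ except with small probability.
\item[(3)] For each $e$, the $e$-th kernels at $x$ of the $Q_i$ with $e_i=e$ form a free family.
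\end{enumerate}
\end{lemma}

\begin{proof}
Call a shape \emph{admissible} if, along some subsequence, there are a bounded space $\cA$ and a set $Y$ of zeros with $\mu(Y)\ge n^{-o(1)}\rho$ such that each $x\in Y$ has a presentation of this shape with $Q\in\cA^m$. Taking $Q_{m_0+1}=F-f_0(T_1,\dots,T_{m_0})$ with weight $d-1$ shows that an admissible shape exists. Fix a minimal one. Enlarge $\cA$ to contain $1$, $F$ and all products of at most $d$ of its original elements. Let $D$ bound the degrees in $\cA$.

\emph{Proof of (1) and (2).} Choose a subsequence, a constant $c_1>0$, a positive proportion of $Y$, and for each of its points $x$ subspaces $\mathcal N_x^t\subseteq\cA$ ($0\le t\le D$) whose elements have $t$-th kernels of density at most $n^{-c_1}$. Require the dimensions to be independent of $x$, and choose everything so that their sum is maximal. Adding one more polynomial with a small kernel would increase this sum. So, after discarding an $o(1)$ proportion of the points, the $t$-th kernel of every $G\notin\mathcal N^t_x$ has substantial density. Rename the remaining set $Y$, and put
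\[
\tau_x(G)=\max\{t:G\notin\mathcal N_x^t\}.
\]
Whether a pair $(Q,f)$ from the original space is a presentation at $x$ depends only on $\tau_x$. Choosing one presentation for each profile gives (1).

Let $c_0=c_1/(2D)$. A union bound over a basis of $\mathcal N^t_x$ shows that, except with small probability, the $t$-th kernels of all its elements vanish on $\Sigma$. Now reveal disjoint random $t$-tuples from $\Sigma$ one at a time, and track the subspace of $G\in\cA$ whose kernel vanishes on all tuples revealed so far. While this subspace is not contained in $\mathcal N_x^t$, each new tuple lowers its dimension with substantial probability. There are polynomially many tuples, so it ends up inside $\mathcal N^t_x$ except with tiny probability. This proves (2).

\emph{Proof of (3).} By the diagonal argument, it suffices to show that no test has small density at a positive proportion of $Y$ along a subsequence. Suppose that $\Phi$ is such a test, of minimal order, for the kernels of some degree $e$. Since the $T_i$ are free, $\Phi$ involves the kernel of some $Q_{i_0}$ with $i_0>m_0$. Apply Lemma~\ref{pin} to this kernel. By minimality, $\Phi_{i_0}$ has substantial density at all but an $o(1)$ proportion of $Y$.

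By Markov's inequality, a positive proportion of the points $x\in Y$ therefore have a substantial fraction of tuples $P$ with the following three properties:
\begin{itemize}
\item $\Phi_{i_0}(P)\ne0$;
\item $\Phi(\,\cdot\,,P)$ has small density;
\item $\partial_SQ_i$ has local degree at most $e-|S|$ whenever $e_i=e$, $S\subseteq P$ and $|S|<e$.
\end{itemize}
By averaging, a single $P$ works for a substantial proportion of $Y$. At these points, the polynomial
\[
Q'=\sum_{i:\,e_i=e}\Phi_i(P)Q_i-R_P\big((\partial_SQ_i)_{S,i}\big)
\]
has local degree at most $e-1$. Solve this equation for $Q_{i_0}$ and substitute into $f$. This replaces $Q_{i_0}$ by $Q'$ and the $\partial_SQ_i$, all of smaller weight. (If $e=1$, we use the constant $Q'(x)$ in place of $Q'$.) The top-weight part of $f$ is still $f_0$. As $P$ is fixed, the new polynomials lie in one bounded space. So a smaller shape is admissible, a contradiction.
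\end{proof}

\subsection{Proof of Proposition~\ref{dense}}

Apply Lemma~\ref{present}. Choose a constant $\beta<\min(c_0/2,1/4)$ so small that the bound in Lemma~\ref{clusterlem}(2) is at most $n^{-1/2+\eps/4}$. Then choose $\gamma<\min(\beta/2,\eps/4,1/10)$, and put $B=n^{1/2-\gamma}$.

Given a presentation, let $S_e$ be the variety of those values of the variables of weight at most $e$ for which $f$ vanishes identically in the remaining variables. For $x\in Y$ put $q=Q(x)$, so that $f(q)=0$. The \emph{level} of $x$ is the least $e\ge1$ with $q_{\le e}\in S_e$. Shrinking $Y$, we may assume that all its points have the same level $e$.

\medskip\textbf{Case 1: $e=1$.} To each profile $\tau_x$ attach the tuple $\lambda$ of the $Q_i$ of weight one, and the variety $S_1$. (This tuple is nonempty, as $f\ne0$.) To every other profile attach the zero tuple and the empty variety. The determinant of $M$ is a test, so by Lemma~\ref{present} the hypothesis of Theorem~\ref{T} holds. Hence some presentation satisfies $d_{S_1}(B)\ge n^{-o(1)}\rho$.

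The variety $S_1$ is cut out by the coefficients of $f$, viewed as a polynomial in the variables of weight above one. Let $g_1$ be their greatest common divisor. Then $S_1$ lies in the union of $\{g_1=0\}$ and a variety of bounded degree and codimension at least two. By \eqref{SZ}, the latter has density $O(n^{-1+2\gamma})$, which is negligible in comparison with $n^{-o(1)}\rho$. So some irreducible factor $g$ of $g_1$ has the required density. Since $g$ divides $f$, its leading form divides $f_0$.

\medskip\textbf{Case 2: $e\ge2$.} We derive a contradiction. Put $j=e-1$, and let $k$ be a large constant. Let $J_1,\dots,J_j$ be uniformly random disjoint sets of size $\lceil n^\beta\rceil$, with union $J$. Call $x\in Y$ \emph{regular} if:
\begin{itemize}
\item the cell $(J,x)$ belongs to the family $\mathcal C$ of Lemma~\ref{clusterlem} and has profile $\tau_x$;
\item for a $\gamma$-sample $\Sigma$ of $[n]\setminus J$, both $(\Sigma,x)$ and $(J\cup\Sigma,x)$ have profile $\tau_x$, except with small probability.
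\end{itemize}
By Lemma~\ref{present}(2) and Markov's inequality, each $x\in Y$ is regular with probability $1-o(1)$. Regular points in the same cell have the same presentation.

\emph{There are many boxes.} Take a uniformly random $x$, and write $y=x_{[n]\setminus J}$ and $h_{i,0}=x_{J_i}$. Let $h_{i,1},\dots,h_{i,k}\in\{-1,1\}^{J_i}$ be independent and uniform. These define a box with vertices
\[
x_{\mathbf a}=(h_{1,a_1},\dots,h_{j,a_j},y),\qquad\mathbf a\in\{0,\dots,k\}^j.
\]
Let $\theta$ be the density of regular points in $(J,x)$. Then $\EE\theta\ge n^{-1+\eps-o(1)}$, while $\PP[\theta>0]\le n^{-1/2+\eps/4}$. Applying H\"older's inequality once for each $J_i$, and then Jensen's inequality, we see that all vertices are regular with probability at least
\[
\EE\theta^{(k+1)^j}\ge\eta:=n^{-1-(1/2-\eps/2)(k+1)^j}.
\]

For $x\in Y$, contract the $e$-th kernels at $x$ of the $Q_c$ with $e_c=e$ successively against $h_{i,a_i}-h_{i,0}$, for $i=1,\dots,j$. This gives $1$-kernels $T_{c,\mathbf a}$ for $\mathbf a\in[k]^j$; let $r$ be their number. The determinant $\det(T_{c,\mathbf a}(v_\nu))$ is a test in $(v_1,\dots,v_r)$. By Lemma~\ref{present}(3) and $j$ applications of Lemma~\ref{contract}, for each $x\in Y$ this test has substantial density except with probability $o(\eta)$.

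We can therefore fix the $J_i$ and the $h_{i,a}$ so that a set $Y'\subseteq\{-1,1\}^{[n]\setminus J}$ of measure at least $\eta/2$ has the following property. For each $y\in Y'$, all vertices are regular and the determinant has substantial density.

\emph{There are few boxes.} Let $\cA'$ be the bounded space spanned by the polynomials $y\mapsto G(x_{\mathbf a})$, for $G\in\cA$ and all $\mathbf a$. Let $y\in Y'$ and $x=x_{\mathbf 0}$, and suppose that $(\Sigma,x)$ and $(J\cup\Sigma,x)$ have profile $\tau_x$. The profile $\tau'$ of $\cA'$ on $(\Sigma,y)$ then determines $\tau_x$, and hence $(Q,f)$.

For $\mathbf a\in[k]^j$, let $\lambda_{c,\mathbf a}\in\cA'$ be the $j$-fold difference of $Q_c$ over the vertices whose $i$-th index is $0$ or $a_i$ for each $i$. Since $Q_c$ has degree at most $e_c$ on $(J\cup\Sigma,x)$, we have the following on $(\Sigma,y)$.
\begin{itemize}
\item If $e_c=e$, then $\lambda_{c,\mathbf a}$ is affine, with coefficients $T_{c,\mathbf a}(v)$.
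\item If $e_c<e$, then $\lambda_{c,\mathbf a}$ is constant. Its value is determined by $\tau'$, because $1\in\cA'$.
\end{itemize}
Attach to $\tau'$ the tuple $\lambda=(\lambda_{c,\mathbf a})_{e_c=e}$ and the following variety $S\subseteq\CC^r$. Consider all arrays $(q_c(\mathbf a))$, indexed by $e_c\le e$ and $\mathbf a\in\{0,\dots,k\}^j$, such that
\[
q_{\le e}(\mathbf a)\in S_e\quad\text{and}\quad q_{<e}(\mathbf a)\notin S_{e-1}\qquad\text{for all }\mathbf a,
\]
and whose $j$-fold differences for $e_c<e$ are the constants above. Let $S$ be the Zariski closure of the set of vectors of $j$-fold differences for $e_c=e$ of such arrays. By B\'ezout's theorem $S$ has bounded degree, so it is cut out by polynomials of bounded degree. To profiles not arising in this way attach the zero tuple and the empty variety. All vertices of our box have level $e$ and the same presentation, so $\lambda(y)\in S$.

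To bound the dimension of $S$, fix the at most $N_0=mj(k+1)^{j-1}$ entries of the array in which some $a_i$ is zero. This determines $q_{<e}(\mathbf a)$ for every $\mathbf a\in[k]^j$. As $q_{<e}(\mathbf a)\notin S_{e-1}$, the condition $q_{\le e}(\mathbf a)\in S_e$ confines the weight-$e$ coordinates at $\mathbf a$ to a proper subvariety. So $S$ has codimension at least $k^j-N_0$.

The hypothesis of Theorem~\ref{T} holds for $\cA'$ and $Y'$. Together with \eqref{SZ}, it gives
\[
\tfrac12n^{-1-(1/2-\eps/2)(k+1)^j}\le\mu(Y')\le n^{-(1/2-\gamma)(k^j-N_0)+o(1)}.
\]
Since $\gamma<\eps/4$ and $N_0=O(k^{j-1})$, this is false for large $k$. \qed

\section{Proofs of the main results}\label{proofs}

To pass from general $b$ to the dense case we merge the variables into $b$ random signed groups, as in Peres's argument for noise sensitivity \cite{Per}.

\begin{proof}[\textbf{Proof of Theorem~\ref{inverse}}]
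Suppose that the theorem fails, and take a sequence of counterexamples with $r_0\to\infty$ and $b\to\infty$. We will find the required objects along a subsequence, with $r$ bounded. Note that $b=O(n)$. We omit rounding of $b$. In this proof, the words small, tiny and substantial refer to $b$ in place of $n$. Let $T$ be the multilinear degree-$d$ part of $F$. There are only $O(n^{d-1})$ other monomials of degree at most $d$.

Let $s=\lceil n/b\rceil$, and let $I_1,\dots,I_b$ be independent, each consisting of $s$ independent uniform samples from $[n]$. For a $t$-kernel $\Phi$, let $h(\Phi)$ be the probability that $\Phi$ is nonzero somewhere on $I_1\times\dots\times I_t$. Call $\Phi$ \emph{light} if $h(\Phi)$ is small, and \emph{heavy} if $h(\Phi)$ is substantial. We record three facts.
\begin{itemize}
\item If $\Phi$ has $cbn^{t-1}$ nonzero values, then $h(\Phi)\ge1-e^{-c}$, because the product contains $s$ independent uniform tuples. So $T$ is heavy, and a light kernel has $o(bn^{t-1})$ nonzero values.
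\item Sums and symmetrizations of light kernels are light, as are their products with arbitrary kernels.
\item A given index lies in $I_1$ with probability $O(1/b)$. So a kernel supported on tuples meeting a fixed bounded set is light. For the same reason, a product of heavy kernels in disjoint sets of arguments is heavy.
\end{itemize}

\emph{Step 1: decomposing $T$.} Consider, along all subsequences, representations
\begin{equation}\label{rep}
T=f_0(T_1,\dots,T_{m_0})+(\text{a light kernel}),
\end{equation}
where the $T_i$ are forms of fixed positive degrees at most $d$ and $f_0$ is weighted homogeneous of degree $d$. One such representation is $T=T_1$. Choose one whose list of degrees is minimal, in the order used for shapes.

We claim that every test in the forms of a given degree $e$ is heavy. Otherwise, take a test $\Phi$ of minimal order $l$ that is light along a subsequence, and apply Lemma~\ref{pin}. The test $\Phi_{c_0}$ is heavy. By Markov's inequality, there is an outcome of $I_{e+1},\dots,I_{el}$ whose product contains a tuple $P$ with $\Phi_{c_0}(P)\ne0$, and for which the conditional probability in the definition of $h(\Phi)$ is small. Then $\Phi(\,\cdot\,,P)$ is light. So, up to a light kernel, $T_{c_0}$ is a linear combination of the other forms of degree $e$ plus a polynomial in forms of lower degree. Substituting this into \eqref{rep} contradicts minimality.

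Let $\Phi^*$ be the product, in disjoint sets of arguments, of $T$ and the first $l$ tests in some enumeration. If $l\to\infty$ slowly enough, then $\Phi^*$ is heavy, and all constants below that depend on its number $t$ of arguments are substantial.

\emph{Step 2: merging variables.} Assign each index in $\bigcup_aI_a$ to a uniformly random set containing it. This gives disjoint groups $U_a\subseteq I_a$. Given $I_1,\dots,I_t$, a tuple in their product lies in $U_1\times\dots\times U_t$ with probability at least $t^{-t}(1-t/n)^{sb}=\Omega_t(1)$. So, with substantial probability, $\Phi^*$ is not identically zero on a substantial fraction of the $t$-tuples of distinct groups. Except with small probability, the light kernel in \eqref{rep} vanishes identically on all but a small fraction of the $d$-tuples of groups. Fix groups with both properties.

Choose independent uniform signs $\sigma_i$. Substitute $t_i=\sigma_iy_a$ for $i\in U_a$, and $t_i=\sigma_i$ for the remaining indices. This gives a polynomial $F'$ on $\{-1,1\}^b$, and $\rho$ is the expectation over $\sigma$ of $\PP_y[F'(y)=0]$. For a kernel $\Phi$ define
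\[
\Phi'(a_1,\dots,a_t)=\sum_{i_1\in U_{a_1},\dots,i_t\in U_{a_t}}\sigma_{i_1}\cdots\sigma_{i_t}\Phi(i_1,\dots,i_t).
\]
This operation respects products and tests, and $T'$ is the degree-$d$ part of $F'$. If $\Phi$ is not identically zero on a $t$-tuple of groups, then $\Phi'$ is nonzero there with probability at least $2^{-t}$. Changing the signs in one group changes the density of $\Phi'$ by at most $t/b$. By McDiarmid's inequality, $(\Phi^*)'$ has substantial density except with tiny probability. So we can fix $\sigma$ such that this holds and $\PP_y[F'=0]\ge\rho/2$.

\emph{Step 3: conclusion.} Now $F'$, $f_0$ and $T_1',\dots,T_{m_0}'$ satisfy the hypotheses of Proposition~\ref{dense}, with $b$ and $\eps/2$ in place of $n$ and $\eps$. We obtain an irreducible $g_0$, a factorization $f_0=g_0^{\tp}f_1$, and an invertible affine map $\varphi$ such that $g=g_0\circ\varphi$ satisfies (2).

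Let $z$ be the vector of linear forms obtained by substituting $T_i$ for each weight-one variable of $f_0$, and $0$ for each other variable of $g_0$. Let $(L_1,\dots,L_r)$ be the preimage of $z$ under the linear part of $\varphi$, and let $G=f_1(T_1,\dots,T_{m_0})$. Then $g^{\tp}(L_1,\dots,L_r)G=f_0(T_1,\dots,T_{m_0})$. By \eqref{rep}, this differs from $F$ in $o(bn^{d-1})$ coefficients, which gives (1).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{linear}}]
Let $\alpha$ be the claimed exponent, either $\kappa$ or $1$. Suppose that $\rho\ge b^{-\alpha+\eps}$, where $b$ is large and $\eps<1$. Apply Theorem~\ref{inverse} with $\eps'=\eps/10$. By (1) and the hypothesis, $g^{\tp}$ has no linear factor. Binary forms split over $\CC$, so $g$ is not a polynomial in two linear forms. Under the second hypothesis we also have $\deg g\ne3$. Theorem~\ref{DG} and (2) now give
\[
b^{-\eps'}\rho=O(B^{-2\alpha+\eps'})=O(b^{-\alpha+3\eps'}),
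\]
a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
Argue in the same way. This time $g^{\tp}(L_1,\dots,L_r)G$ must be irreducible, so $\deg g=d$ and $g^{\tp}$ is irreducible over $\FF$. If $g$ is not a polynomial in two linear forms, Theorem~\ref{DG} finishes the proof as before.

Otherwise $\FF=\RR$, $d=2$, and $g^{\tp}$ is a semidefinite form of rank two. Choose two coordinates on which it is definite, and fix the others. The real zeros of $g$ in each such plane form an ellipse, a point or the empty set. An ellipse contains $O(B^{\eps'})$ integer points of $[-B,B]^2$. Indeed, five such points determine it, and give it an integer equation with coefficients of size $B^{O(1)}$. Completing squares reduces this to $X^2+DY^2=N$ with $1\le D,N\le B^{O(1)}$, and the divisor bound applies. So $g$ vanishes on an $O(B^{-2+\eps'})$ fraction of the box, and we reach the same contradiction.
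\end{proof}

\section{Concluding remarks}

The case $d=3$ of Costello's conjecture remains open, but it is now purely a question of number theory. By Theorem~\ref{inverse}, it follows from the uniform bound $O_{r,\eps}(B^{r-2+\eps})$ for the integer zeros of cubics with absolutely irreducible leading form. Jin, Kwan, Sauermann and Wang \cite{JKSW} explain why such a bound also appears to be necessary.

Our proof uses compactness and gives no explicit rate for the factor $b^{\eps}$. This factor cannot be replaced by a constant, as the multiplication table example in \cite[Question Q3]{JKSW} shows. It would be interesting to determine its true size.

Finally, Theorem~\ref{T} applies to varieties of any codimension. It may therefore be useful for the joint anticoncentration of several polynomials, which is the subject of \cite[Question Q4]{JKSW}.

\end{document}
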